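\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Pf}{\mathrm{Pf}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{Reflection groups, $G_2$ geometry and Ricci pinching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A closed $G_2$ structure on a compact manifold satisfies an integral inequality of Bryant, which limits how close its metric can be to an Einstein metric. The structures which attain equality are called extremally Ricci--pinched, and all compact examples in the literature are locally homogeneous. We construct infinitely many which are not. They are four--torus bundles over a single closed hyperbolic three--manifold, their monodromy is Zariski dense in $SL(4,\R)$, and no two of them are locally isometric. Another example fibres over a graph manifold. We also give a pointwise obstruction to the Einstein condition: if a closed $G_2$ structure with torsion $\tau\neq 0$ is Einstein, then $|\tau\wedge\tau\wedge\tau|$ has no local maximum.
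\end{abstract}
\maketitle

\section{Introduction}
Take a four--torus, and let $u$ be a two--form on it whose coefficients are constant along the torus but depend on a point of a three--manifold $B$. The wedge product gives the space of such two--forms a metric of signature $(3,3)$. If $u$ is a spacelike immersion of $B$, and $\vol_B$ is a volume form with the appropriate orientation, then
\begin{equation}\label{semiflat}
\phi=\vol_B+du
\end{equation}
is a closed $G_2$ structure \cite{Baraglia}. The flat structure comes from a linear map $u$. The closed structure found by Dunajski and Godli\'nski \cite{DG} on the moduli space of the rational sextics $(y+Q(x))^2+P(x)^3=0$ also has this shape: the coefficients of the cubic $Q$ are coordinates on the fibre, and those of the quadratic $P$ are coordinates on the base. The other curved structure in their classification is Bryant's weak holonomy metric on $SO(5)/SO(3)$, which is Einstein but not closed.

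It is hard to have both properties at once. A closed $G_2$ structure has a torsion two--form $\tau$ with values in $\mathfrak g_2$, defined by $d{*\phi}=\tau\wedge\phi$, and its scalar curvature is $-\frac12|\tau|^2$. Bryant \cite{Bryant} proved that on a compact manifold
\begin{equation}\label{pinch}
\int|\mathrm{Ric}^0|^2\;\geq\;\frac{4}{21}\int \mathrm{Scal}^2 ,
\end{equation}
where $\mathrm{Ric}^0$ is the trace--free Ricci tensor, and that equality holds if and only if
\begin{equation}\label{erp}
d\tau=\tfrac16|\tau|^2\phi+\tfrac16*(\tau\wedge\tau).
\end{equation}
Solutions of (\ref{erp}) with $\tau\neq0$ are called \emph{extremally Ricci--pinched} (ERP). In the sense of (\ref{pinch}) they are the best substitutes for Einstein metrics. Ball \cite{Ball} showed that there are five homogeneous ERP structures up to scale, and found a complete non--compact inhomogeneous one. The compact examples described in \cite{Bryant,KL,Ball} are all locally homogeneous, and Kennon's recent study \cite{Kennon} records that no others are known. We shall consider two questions.
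\begin{itemize}
\item Is the equality case of (\ref{pinch}) rigid? That is, must a compact ERP manifold be locally homogeneous, or at least be modelled on one of finitely many local geometries?
\item Is there a pointwise obstruction behind the absence of closed $G_2$ structures which are Einstein and not Ricci--flat?
\end{itemize}
Our main result answers the first question in the negative.

\begin{theo}\label{main}
There exist a closed hyperbolic three--manifold $B$ and an infinite sequence of four--torus bundles over $B$, whose total spaces carry ERP closed $G_2$ structures with the following properties.
\begin{itemize}
\item[1.] The monodromy group is Zariski dense in $SL(4,\R)$.
\item[2.] Every local Killing vector is a translation along the fibres. In particular the metric is not locally homogeneous.
\item[3.] No two of these manifolds are locally isometric, even after a constant rescaling, and no two are homotopy equivalent.
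\end{itemize}
There is also a compact example with properties {\rm 1} and {\rm 2} whose base is a graph manifold admitting none of the eight Thurston geometries.
\end{theo}

The second question has a positive answer.

\begin{theo}\label{einstein}
Let $\phi$ be a closed $G_2$ structure on a connected, possibly incomplete, manifold. If its metric is Einstein and not Ricci--flat, then the function $|\tau\wedge\tau\wedge\tau|$ has no local maximum.
\end{theo}

Thus the torsion of such a structure cannot lie in a single $G_2$ orbit on any open set, and in particular the structure cannot be locally homogeneous. Ball \cite{Ball} had excluded the two singular types of orbit, and Fern\'andez, Fino and Manero \cite{FFM} had excluded left--invariant structures on solvable groups. Theorem \ref{einstein} also implies the theorem of Bryant \cite{Bryant} and Cleyton and Ivanov \cite{CI} that there are no compact examples, which Payne \cite{Payne} has extended to complete manifolds. It falls short of settling the local problem: we do not know whether incomplete examples exist.

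The proof of Theorem \ref{main} uses two known results. Ball \cite{Ball} discovered that (\ref{semiflat}) is ERP when $u$ is a maximal immersion into a pseudo--hyperbolic quadric, and Seppi, Smith and Toulisse \cite{SST} solved the Plateau problem at infinity in this quadric. Both are recalled in Section \ref{sec_max}. What remains is to find a closed three--manifold group in $SL(4,\Z)$ which preserves a suitable sphere at infinity. One would like to bend a cocompact arithmetic lattice in $SO(3,1)$, but every four--dimensional subspace of $\Lambda^2\Q^4$ contains a null vector, so the lattices which arise in this way have cusps. We shall instead write down six integral two--forms whose reflections generate the Coxeter group of a cube (Section \ref{sec_ex}). The invariant sphere is constructed in Section \ref{sec_sphere}, and the proof is completed in Section \ref{sec_sym}. The use of Coxeter groups in pseudo--hyperbolic geometry is due to Danciger, Gu\'eritaud and Kassel \cite{DGK} and Lee and Marquis \cite{LM}, and Pell's equation has been used to find integral points in families of representations by Long and Reid \cite{LR}. Theorem \ref{einstein} is proved in Section \ref{sec_ein}, which can be read independently.

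\section{$G_2$ structures from maximal submanifolds}\label{sec_max}
Let $E=\R^4$ with coordinates $y^1,\dots,y^4$, and let $V=\Lambda^2E^*$. We identify $V$ with the skew $4\times4$ matrices and define a bilinear form by $\alpha\wedge\beta=\la\alpha,\beta\ra\,dy^{1234}$. For $m,n\in\R^3$ we write $\beta=(m;n)$ if
\[
(\beta_{12},\beta_{13},\beta_{14})=\tfrac12(m+n),\qquad
(\beta_{34},\beta_{42},\beta_{23})=\tfrac12(m-n).
\]
Then
\[
q(\beta):=\la\beta,\beta\ra=2\,\Pf(\beta)=\tfrac12\big(|m|^2-|n|^2\big),
\]
and $\beta$ is an integer matrix if and only if $m,n\in\Z^3$ and $m\equiv n \pmod 2$. An element $g\in SL(4,\R)$ acts on $V$ by $\beta\mapsto g\beta g^T$, and on $E$ by the inverse transpose. Each spacelike three--plane in $V$ is the space of self--dual forms of a unique Euclidean metric on $E$ with volume form $dy^{1234}$. This identifies the Grassmannian of such planes with $X=SL(4,\R)/SO(4)$.

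Let $H^{3,2}=\{q=-2\}\subset V$. A spacelike three--manifold $\Sigma\subset H^{3,2}$ is \emph{maximal} if its mean curvature in $H^{3,2}$ vanishes. Let $u:\Sigma\to V$ be the inclusion, regarded also as a two--form on $\Sigma\times E$. Put $h=\frac12\la du,du\ra$, and let $\G:\Sigma\to X$ be the Gauss map.

\begin{prop}[Ball \cite{Ball}]\label{prop_ball}
If $\Sigma$ is maximal and suitably oriented, then $\phi=\vol_h+du$ is an ERP closed $G_2$ structure on $\Sigma\times E$. Its metric at $(x,y)$ is $h+\G(x)$, and its scalar curvature is $-9$.
\end{prop}
\begin{proof}
Write $du=\sum e^i\wedge\omega_i$, where $e^1,e^2,e^3$ is orthonormal for $h$. Then $\la\omega_i,\omega_j\ra=2\delta_{ij}$. For exactly one orientation of the $e^i$ there is a basis $e^4,\dots,e^7$ of $E^*$ such that $e^{4567}=dy^{1234}$ and
\[
\omega_1=e^{45}+e^{67},\qquad \omega_2=e^{46}-e^{57},\qquad \omega_3=-e^{47}-e^{56}.
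\]
With this orientation $\phi$ is the standard three--form of \cite{Bryant}, and
\[
*\phi=dy^{1234}+e^{23}\wedge\omega_1+e^{31}\wedge\omega_2+e^{12}\wedge\omega_3 .
\]
Hence $d\phi=0$ and $d{*\phi}=\Delta_hu\wedge\vol_h$, where $\Delta_h=\mathrm{div}\,\mathrm{grad}$. Maximality says that $\Delta_hu$ is proportional to $u$, and applying $\Delta_h$ to $q(u)=-2$ gives $\Delta_hu=3u$. The form $u$ is orthogonal to the $\omega_i$, so it is anti--self--dual and lies in $\mathfrak g_2$. Therefore
\[
\tau=3u,\qquad |\tau|^2=18,\qquad *(\tau\wedge\tau)=-18\,\vol_h ,
\]
and $d\tau=3(\phi-\vol_h)$ is equation (\ref{erp}).
\end{proof}

This structure, including the choice of orientation, is invariant under translations of $E$ and under the stabiliser of $\Sigma$ in $SL(4,\R)$. If $\Gamma\subset SL(4,\Z)$ acts freely, properly and cocompactly on $\Sigma$, then $\phi$ descends to the compact torus bundle
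\begin{equation}\label{bundle}
M=(\Sigma\times E/\Z^4)/\Gamma\longrightarrow B=\Sigma/\Gamma .
\end{equation}

The boundary at infinity of $H^{3,2}$ is the set of null rays in $V$. We identify it with $S^2\times S^2$ by normalising $|m|=|n|=1$. We shall need the following case of the main theorem of \cite{SST}.

\begin{theo}[Seppi--Smith--Toulisse]\label{plateau}
Let $\Lambda\subset S^2\times S^2$ be the graph of a $1$--Lipschitz map $m\mapsto n$, and assume that $\Lambda$ contains no pair of opposite rays. Then there is a unique complete connected maximal spacelike three--manifold $\Sigma\subset H^{3,2}$ whose boundary at infinity is $\Lambda$. It is diffeomorphic to $\R^3$.
\end{theo}

By elliptic regularity $\Sigma$ is real analytic.

\section{Examples of reflection groups}\label{sec_ex}
Let $\epsilon\in\{0,1\}$, and let $k,l$ be positive integers such that
\begin{equation}\label{pell}
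3l^2=7k^2+2\epsilon k-4-\epsilon .
\end{equation}
Consider the six two--forms
\begin{equation}\label{roots}
\begin{aligned}
\alpha_1&=(2,0,0;\,0,0,0),&\qquad \alpha_2&=(-3,-1,0;\,1,1,2),\\
\alpha_3&=(0,2,0;\,0,0,0),& \alpha_4&=(0,-3,-1;\,2,-1,1),\\
\alpha_5&=(0,0,2;\,0,0,0),& \alpha_6&=(-\epsilon,0,-3k;\;k+l,\,\epsilon-k+l,\,\epsilon-l).
\end{aligned}
\end{equation}
Equation (\ref{pell}) implies $l\equiv k+\epsilon \pmod 2$, so they are integer matrices. They form a basis of $V$, because the $n$--components of $\alpha_2,\alpha_4,\alpha_6$ have determinant $9l$. Using (\ref{pell}) once more we find
\begin{equation}\label{gram}
\big(\la\alpha_i,\alpha_j\ra\big)=
\begin{pmatrix}
2&-3&0&0&0&-\epsilon\\
-3&2&-1&0&0&0\\
0&-1&2&-3&0&0\\
0&0&-3&2&-1&0\\
0&0&0&-1&2&-3k\\
-\epsilon&0&0&0&-3k&2
\end{pmatrix}.
\end{equation}
This is a generalised Cartan matrix. The reflections $s_i(v)=v-\la v,\alpha_i\ra\alpha_i$ therefore generate a Coxeter group $W\subset O(V)$, in which the order $m_{ij}$ of $s_is_j$ is $2$, $3$ or $\infty$ according as $\la\alpha_i,\alpha_j\ra$ is $0$, $-1$ or at most $-2$ \cite[Chapter 3]{Kac}. The group $W$ is discrete because it preserves a lattice. It acts irreducibly, because (\ref{gram}) is non--degenerate and its diagram is connected.

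As an abstract group $W$ depends only on $\epsilon$. It is the reflection group of a cube whose pairs of opposite faces are $(F_1,F_2)$, $(F_3,F_4)$, $(F_5,F_6)$, with dihedral angles $\pi/m_{ij}$.

\subsection*{Example 1}
Let $\epsilon=1$. The edges $F_2\cap F_3$, $F_4\cap F_5$ and $F_6\cap F_1$ have angle $\pi/3$, and all other angles are right. This is a Lambert cube. Each of its three belts of four faces contains an acute angle, so by Andreev's theorem \cite{Andreev} it is a compact polyhedron in hyperbolic three--space. Equation (\ref{pell}) reads $(7k+1)^2-21l^2=36$, and has the solutions
\begin{equation}\label{solutions}
7k+1+l\sqrt{21}=6\Big(\frac{5+\sqrt{21}}{2}\Big)^j,\qquad j=1,3,5,\dots
\end{equation}
To see that $k$ is an integer, write the right hand side as $3(T_j+U_j\sqrt{21})$ with $T_j,U_j\in\Z$. Then $T_0=2$, $T_1=5$ and $T_{j+1}=5T_j-T_{j-1}$, so $3T_j\equiv1\pmod 7$ for odd $j$. The first two solutions are $(k,l)=(2,3)$ and $(47,72)$.

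\subsection*{Example 2}
Let $\epsilon=0$ and $k=l=1$. The belt formed by $F_1,F_2,F_5,F_6$ now has only right angles. Cutting the cube along the square which crosses this belt splits $W$ as the amalgam of
\begin{equation}\label{amalgam}
\la s_1,s_2,s_3\ra\times\la s_5,s_6\ra\qquad\mbox{and}\qquad
\la s_1,s_2\ra\times\la s_4,s_5,s_6\ra
\end{equation}
over $\la s_1,s_2\ra\times\la s_5,s_6\ra$, where the brackets denote generated subgroups. The square is a Euclidean orbifold, and each half of the cube is the product of a two--dimensional orbifold with a mirrored interval. Every closed orientable manifold which covers this cube orbifold is therefore a graph manifold.

\subsection{The lift to $SL(4,\Z)$}
\begin{prop}\label{prop_lift}
There is a torsion--free subgroup $\Gamma$ of finite index in the abstract group $W$, depending only on $\epsilon$, whose action on $V$ is induced by a faithful representation $\mu:\Gamma\to SL(4,\Z)$. The image of $\mu$ is Zariski dense in $SL(4,\R)$.
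\end{prop}
\begin{proof}
The map $\beta\mapsto\beta^*=\Pf(\beta)\beta^{-1}$ extends linearly to $V$. Polarising $\beta\beta^*=\Pf(\beta)$ gives
\begin{equation}\label{clifford}
\alpha\beta^*+\beta\alpha^*=\la\alpha,\beta\ra .
\end{equation}
As $\Pf(\alpha_i)=1$, this implies $\alpha_i\beta^*\alpha_i=-s_i\beta$, and hence $\alpha_i^{-1}\beta\alpha_i^{-1}=-(s_i\beta)^*$. It follows that $g=\alpha_i\alpha_j^{-1}\in SL(4,\Z)$ satisfies $g\beta g^T=s_is_j\beta$.

Let $\widetilde W$ be the group generated by involutions $r_1,\dots,r_6$ and a central involution $z$, with the relations $(r_ir_j)^2=z$ if $m_{ij}=2$ and $(r_ir_j)^3=1$ if $m_{ij}=3$. Its quotient by $z$ is $W$. By (\ref{clifford}) the assignment
\[
r_i\mapsto\begin{pmatrix}0&\alpha_i\\ \alpha_i^{-1}&0\end{pmatrix},\qquad z\mapsto-1
\]
is a representation of $\widetilde W$. On the subgroup $\widetilde W^+$ of words of even length in the $r_i$, the upper left block gives a homomorphism to $SL(4,\Z)$ which induces the action of $W$ on $V$. It is injective, since $W$ acts faithfully and $z\mapsto -1$. Thus $\widetilde W^+$ has a torsion--free subgroup $\Gamma$ of finite index. The presentation of $\widetilde W$ does not involve $k$, so the same $\Gamma$ can be used for all $k$. It does not contain $z$, so it embeds in $W$.

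Density is an instance of the phenomenon studied in \cite{BH}, and here it can be checked directly. Let $\mathfrak g\subset\mathfrak{so}(V)=\Lambda^2V$ be the Lie algebra of the Zariski closure of $W$. The elements $s_1s_2$ and $s_5s_6$ are non--trivial boosts, so $\mathfrak g$ contains the bivectors $\alpha_1\wedge\alpha_2$ and $\alpha_5\wedge\alpha_6$. The reflections $s_3,s_4,s_5$ fix $\alpha_1$, and
\[
s_3\alpha_2=\alpha_2+\alpha_3,\qquad s_4\alpha_3=\alpha_3+3\alpha_4,\qquad s_5\alpha_4=\alpha_4+\alpha_5 .
\]
Since $\mathfrak g$ is $W$--invariant, it contains $\alpha_1\wedge\alpha_j$ for $j\leq5$. Finally
\[
s_6(\alpha_1\wedge\alpha_5)=\alpha_1\wedge\alpha_5+3k\,\alpha_1\wedge\alpha_6-\epsilon\,\alpha_5\wedge\alpha_6 .
\]
Thus $\mathfrak g$ contains $\alpha_1\wedge V$, which generates $\mathfrak{so}(V)\cong\mathfrak{sl}(4,\R)$. Passing to a subgroup of finite index does not change $\mathfrak g$.
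\end{proof}

\section{Construction of the invariant sphere}\label{sec_sphere}
We shall place the cube in $V$ so that its images under $W$ form a spacelike polyhedral graph. The required sphere will be the boundary at infinity of this graph.

Let $C=\{v\in V:\la v,\alpha_i\ra\leq0\mbox{ for all }i\}$. Recall from \cite[Chapter 3]{Kac} that if $w=s_{i_r}\cdots s_{i_1}$ is a reduced word, then the roots $\beta_a=s_{i_1}\cdots s_{i_{a-1}}\alpha_{i_a}$, where $a=1,\dots,r$, are distinct, and are combinations of the $\alpha_i$ with non--negative integer coefficients. Applying the reflections one at a time gives
\begin{equation}\label{telescope}
wv-v=-\sum_{a=1}^r\la v,\beta_a\ra\,\alpha_{i_a}.
\end{equation}
If $v\in C$, every term on the right is a non--negative multiple of some $\alpha_i$.

Define $o\in C$ by $\la o,\alpha_i\ra=-1$ for all $i$, and put
\[
K=C\cap\Big\{o+\sum_i x_i\alpha_i\;:\;x_i\geq0,\quad x_1x_2=x_3x_4=x_5x_6=0\Big\}.
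\]
Call $J\subset\{1,\dots,6\}$ a \emph{transversal} if it contains exactly one index from each of $\{1,2\}$, $\{3,4\}$, $\{5,6\}$. The corresponding block of (\ref{gram}) is positive definite, of type $A_1^3$ or $A_2\times A_1$. Let $K_J$ be the part of $K$ on which $x_i=0$ for all $i\notin J$. Then
\begin{equation}\label{outside}
\la v,\alpha_i\ra\leq-1\qquad\mbox{for } v\in K_J,\; i\notin J .
\end{equation}
So $K_J$ is either $[0,\frac12]^3$, or the product of $[0,\frac12]$ with the quadrilateral $\{x,x'\geq0,\;2x-x'\leq1,\;2x'-x\leq1\}$. The eight sets $K_J$ fit together as the octants of a topological cube $K$, whose faces are $F_i=K\cap\alpha_i^\perp$.

Let $\D$ be the quotient of $W\times K$ in which $(w,v)$ is identified with $(ws_i,v)$ whenever $v\in F_i$. This is the Davis complex of $W$ \cite{Davis}. It is a three--manifold, because the faces through any point of the cube generate a finite reflection group. Define $\iota:\D\to V$ by $\iota(w,v)=wv$.

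\begin{lemma}\label{lemma_graph}
If $x,x'\in\D$ are distinct, then $q(\iota x-\iota x')>0$. The $m$--component of $\iota$ is a homeomorphism $\D\to\R^3$.
\end{lemma}
\begin{proof}
Let $v,v'\in K$, and write $v-v'=\beta_+-\beta_-$, where $\beta_\pm$ are non--negative combinations of disjoint sets of the $\alpha_i$. Each of these two sets is indexed by part of a transversal, and $\la\beta_+,\beta_-\ra\leq0$. Hence
\[
q(v-v')\geq q(\beta_+)+q(\beta_-),
\]
which is positive unless $v=v'$. For $w\in W$ we have
\begin{equation}\label{separation}
q(wv-v')=q(v-v')-2\la wv-v,v'\ra ,
\end{equation}
and $\la wv-v,v'\ra\leq 0$ by (\ref{telescope}). Suppose that (\ref{separation}) vanishes. Then $v=v'$ and $\la wv-v,v\ra=0$. If a letter in the reduced word for $w$ does not fix $v$, take the smallest $a$ for which $s_{i_a}v\neq v$. Then $\la v,\beta_a\ra=\la v,\alpha_{i_a}\ra<0$, and (\ref{telescope}) gives $\la wv-v,v\ra<0$. So all the letters fix $v$, and $(w,v)$ and $(1,v')$ are the same point of $\D$. By equivariance this proves the first claim. As $|m|^2\geq2q$, the $m$--component of $\iota$ is injective.

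Now take $v\in K_J$ and $v'=o$. At most four of the roots $\beta_a$ lie in the span of $\{\alpha_i:i\in J\}$. By (\ref{outside}) all the others satisfy $\la v,\beta_a\ra\leq-1$. Formulae (\ref{telescope}) and (\ref{separation}) now give $q(wv-o)\geq2(r-4)$, where $r$ is the length of $w$. The $m$--component of $\iota$ is therefore proper. It is open by invariance of domain, so it is a homeomorphism onto $\R^3$.
\end{proof}

\begin{prop}\label{prop_sigma}
The group $W$ preserves a complete maximal spacelike three--manifold $\Sigma\subset H^{3,2}$. The group $\Gamma$ acts freely and properly on $\Sigma$, and $\Sigma/\Gamma$ is diffeomorphic to the closed manifold $\D/\Gamma$.
\end{prop}
\begin{proof}
Let $\Lambda$ be the set of limits of rays through points of $\iota(\D)$ which tend to infinity. It is $W$--invariant. The function $q$ is bounded on $\iota(\D)=WK$, so these rays are null and $\Lambda\subset S^2\times S^2$. By Lemma \ref{lemma_graph} the projection of $\Lambda$ to the first factor is onto. The same Lemma gives
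\[
2\la\iota x,\iota x'\ra\leq q(\iota x)+q(\iota x'),
\]
and the right hand side is bounded. Rescaling and passing to the limit, we find that any two points $(m;n)$ and $(m';n')$ of $\Lambda$ have a non--positive inner product. This means that $|n-n'|\leq|m-m'|$, so $\Lambda$ is the graph of a $1$--Lipschitz map.

If $v$ and $-v$ both belong to $\Lambda$, then $v$ is orthogonal to all of $\Lambda$. The vectors $v$ of this kind span a totally null $W$--invariant subspace, so by irreducibility there are none. Theorem \ref{plateau} now provides $\Sigma$, which is $W$--invariant because it is unique.

Let $\Sigma_0\subset\Sigma$ be compact. Its tangent planes form a compact subset of $X$. The group $O(V)$ acts properly on $X$ and $W$ is discrete, so only finitely many $w\in W$ satisfy $w\Sigma_0\cap\Sigma_0\neq\emptyset$. Thus $W$ acts properly, and the torsion--free group $\Gamma$ acts freely. Both $\Sigma/\Gamma$ and $\D/\Gamma$ are aspherical three--manifolds with fundamental group $\Gamma$. The second is closed, so $H_3(\Gamma,\Z_2)\neq0$ and the first is closed too. By geometrisation a closed aspherical three--manifold is determined by its fundamental group.
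\end{proof}

\section{Symmetries}\label{sec_sym}
Propositions \ref{prop_ball}, \ref{prop_lift} and \ref{prop_sigma} give a compact ERP manifold (\ref{bundle}) for every solution of (\ref{pell}). Its universal cover $\widetilde M=\Sigma\times E$ is complete, simply connected and real analytic. Consequently local Killing vectors extend to $\widetilde M$, and a local isometry between two such manifolds extends to an isometry of their universal covers \cite[Chapter VI]{KN}.

Let $H$ be the group of linear maps of $E$ with determinant $\pm1$ which preserve the set of metrics $\G(\Sigma)\subset X$. We regard $\Gamma$ as a subgroup of $H$ by means of its action on $E$.

\begin{prop}\label{prop_isom}
The group $H$ is discrete and contains $\Gamma$ with finite index. Every Killing vector of $\widetilde M$ is a translation of $E$. If two of the manifolds $\widetilde M$ are isometric, then the corresponding groups $H$ are conjugate in $GL(4,\R)$.
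\end{prop}
\begin{proof}
The discrete group $\Gamma$ acts properly on $X$, and $\G(\Sigma)$ is the union of the $\Gamma$--translates of a compact set. So $\G(\Sigma)$ is closed, and $H$ is a closed subgroup. Its Lie algebra is normalised by the Zariski dense group $\Gamma$, and is therefore $0$ or $\mathfrak{sl}(4,\R)$. In the second case $\G(\Sigma)$ would be the whole of the nine--dimensional space $X$, which is impossible. Thus $H$ is discrete. It acts properly on $\G(\Sigma)$, on which $\Gamma$ is already cocompact, so the index is finite.

The Ricci tensor of a compact ERP structure has the eigenvalue $-\frac16|\tau|^2$ on the three--dimensional kernel of $\tau$, and vanishes on its orthogonal complement \cite{Bryant}. In our case these eigenspaces are tangent to the factors $\Sigma$ and $E$. An isometry $\Sigma\times E\to\Sigma'\times E$ must therefore have the form $(x,y)\mapsto(f_1(x),f_2(y))$. For every $x$ the map $f_2$ takes the Euclidean metric $\G(x)$ to $\G'(f_1(x))$. Hence $f_2$ is affine, and its linear part has determinant $\pm1$ and carries $\G(\Sigma)$ onto $\G'(\Sigma')$. This proves the last statement.

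Along a one--parameter group of isometries of $\widetilde M$ the linear part of $f_2$ stays in the discrete group $H$. So $f_2$ is a translation and $\G\circ f_1=\G$. The derivative of $\G$ is the second fundamental form $\mathrm{II}$ of $\Sigma$ in $V$. Differentiating $q(u)=-2$ twice gives $\la\mathrm{II}(Z,Z),u\ra=-2h(Z,Z)$, so $\G$ is an immersion. It follows that $f_1$ is the identity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Properties 1 and 2 hold for all our examples, by Propositions \ref{prop_lift} and \ref{prop_isom}.

Let $M_k$ be the manifolds given by the solutions (\ref{solutions}) in Example 1, and let $\mu_k$ denote the action of $\Gamma$ on $E$. They all fibre over the hyperbolic manifold $B=\D/\Gamma$. Some positive power of $s_5s_6$ lies in $\Gamma$, and by (\ref{clifford}) the eigenvalues of $\alpha_5\alpha_6^{-1}$ are the roots of $x^2+3kx+1$. The representations $\mu_k$ are therefore pairwise non--conjugate. The group $\mathrm{Out}(\Gamma)$ is finite by Mostow rigidity, so we obtain the following.
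\begin{itemize}
\item[$(*)$] A given subgroup of $GL(4,\R)$ is conjugate to $\mu_k(\Gamma)$ for only finitely many $k$.
\end{itemize}

Suppose that infinitely many of the $M_k$ are locally isometric. By Proposition \ref{prop_isom} we can conjugate the corresponding groups $\mu_k(\Gamma)$ into a single group $H$, in which they have finite index. The intersection of any two of them has the same index in both, because by Mostow rigidity isomorphic finite index subgroups of $\Gamma$ have the same covolume. So they all have the same index in $H$. But $H$ is finitely generated, and has only finitely many subgroups of a given index. This contradicts $(*)$. Rescaling makes no difference, since all the metrics have scalar curvature $-9$.

The group $\pi_1(M_k)$ is $\Z^4\rtimes\Gamma$, and $\Z^4$ is its largest normal abelian subgroup. It therefore determines $\mu_k(\Gamma)$ up to conjugacy, and by $(*)$ each homotopy type occurs only finitely many times. Property 3 follows on passing to a subsequence.

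In Example 2 the base is a graph manifold. By (\ref{amalgam}) its fundamental group contains $\Z^2$, so it is not hyperbolic. By Proposition \ref{prop_lift} no subgroup of finite index in $\Gamma$ has an infinite normal abelian subgroup, and this excludes the remaining aspherical geometries.
\end{proof}

The Laplacian flow $\partial_t\phi=d\tau$ is known to preserve the ERP condition \cite{FR}. In our examples it is explicit. Multiplying $u$ by a constant in (\ref{semiflat}) amounts to dilating $E$, so $\phi_t=\vol_h+e^{3t}du$ is a solution for all $t\in\R$. We thus obtain infinitely many eternal solutions on compact manifolds which are not locally homogeneous.

\section{The Einstein condition}\label{sec_ein}
We shall now prove Theorem \ref{einstein}. The scalar curvature of an Einstein metric is constant, so we may rescale to make $|\tau|^2=14$. The Einstein condition is then \cite{Bryant}
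\begin{equation}\label{ein}
d\tau=3\phi+\tfrac12*(\tau\wedge\tau).
\end{equation}
At each point $\tau$ can be conjugated into a maximal torus of $\mathfrak g_2$. This gives a unit one--form $e$ and a unitary coframe $\theta_1,\theta_2,\theta_3$ on its kernel such that
\[
\phi=e\wedge\omega+\rho,\qquad *\phi=\tfrac12\omega^2-e\wedge\hat\rho,\qquad \tau=\sum a_j\omega_j ,
\]
where $\omega_j=\frac i2\theta_j\wedge\bar\theta_j$, $\omega=\sum\omega_j$ and $\rho+i\hat\rho=\theta_1\wedge\theta_2\wedge\theta_3$. Here $\sum a_j=0$ and $\sum a_j^2=14$. Put $p=a_1a_2a_3$ and $c_j=a_j^2-7$. Then
\[
a_jc_j=p,\qquad \sum c_j=-7,\qquad |\tau^3|=6|p| .
\]
Equation (\ref{ein}) gives $\tau^2\wedge d\tau=56\,\vol$, so $\tau^3$ cannot vanish on an open set. At a local maximum of $|\tau^3|$ we must therefore have $p\neq0$.

From now on we work where $p\neq0$, and choose the sign of $e$ so that $p>0$. The kernel of $\tau$ is then a line, and $e,\omega,\rho,\hat\rho,p$ are smooth. So are the forms
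\[
\varpi=\sum\frac{\omega_j}{a_j},\qquad \kappa=\sum\frac{\omega_j}{a_j^2},
\]
and the positive definite endomorphism $A$ of $\ker e$ which equals $a_j^2$ on the $j$th complex line. The individual $\omega_j$ will only be used pointwise. Comparing coefficients shows that
\begin{equation}\label{algebra}
\begin{gathered}
\tfrac12*(\tau\wedge\tau)=p\,e\wedge\varpi,\qquad \tau\wedge\omega=-\tfrac12p\,\varpi^2,\\
\omega^2=7\varpi^2-2\tau\wedge\varpi,\qquad 7\varpi-\tau=-p\,\kappa .
\end{gathered}
\end{equation}

\subsection{A foliation by symplectic hypersurfaces}
By (\ref{ein}) the form $p\,e\wedge\varpi$ is closed, so $e\wedge de\wedge\varpi=0$. In six dimensions the wedge product with a non--degenerate two--form is injective on two--forms. Hence $e\wedge de=0$, and locally $e=f\,dt$.

We identify the level sets of $t$ along their orthogonal trajectories, and regard $\omega,\rho,\hat\rho,\tau,\varpi$ as $t$--dependent forms on a six--manifold. For the rest of this section $d$, $*$, $\nabla$, $\mathrm{div}$ and $\vol$ refer to the level sets, and a prime denotes $f^{-1}\partial_t$. The closure of $\phi$ and of $p\,e\wedge\varpi$, the definition of $\tau$, and equation (\ref{ein}) give
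\begin{gather}
d\rho=0,\qquad d(\omega^2)=0,\qquad d\tau=3\rho,\qquad d(fp\,\varpi)=0,\label{leaf}\\
\tau'=3\omega+p\,\varpi,\qquad \omega\wedge\omega'+f^{-1}d(f\hat\rho)=\tau\wedge\omega .\label{evol}
\end{gather}
Put $\eta=d\log|fp|$, so that $d\varpi=-\eta\wedge\varpi$. We apply $d$ to the formula for $\omega^2$ in (\ref{algebra}). Since $\rho\wedge\varpi=0$, the result is $\eta\wedge\varpi\wedge\kappa=0$. The coefficient of $\omega_2\wedge\omega_3$ in $\varpi\wedge\kappa$ is $-a_1/c_1^2\neq0$, and similarly for the other two coefficients. Therefore $\eta=0$. After reparametrising $t$ we have
\[
f=1/p,\qquad d\varpi=0,\qquad d(\varpi'/p)=0 ,
\]
where the last equation is the $t$--derivative of the second.

Next we differentiate the same formula for $\omega^2$ with respect to $t$, and use (\ref{evol}). This yields
\begin{equation}\label{key}
d\hat\rho-p^{-1}dp\wedge\hat\rho=p\,\kappa\wedge\varpi'+3\,\varpi\wedge\omega+\tfrac12p\,\varpi^2 .
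\end{equation}

\subsection{The maximum principle}
\begin{prop}\label{prop_max}
Wherever $p>0$ we have
\begin{equation}\label{ineq}
p'+p^2\,\mathrm{div}\big(p^{-3}A\nabla p\big)\;\geq\;4 .
\end{equation}
\end{prop}
\begin{proof}
At a given point write
\[
\varpi'=\sum\frac{y_j}{a_j^2}\,\omega_j+Y_1+Y_2+Y_3+Z .
\]
Here $Z$ has type $(2,0)+(0,2)$, the form $Y_1$ is the real part of a multiple of $\theta_2\wedge\bar\theta_3$, and $Y_2,Y_3$ are defined cyclically. Put $b_j=3+c_j-y_j$.

The endomorphism $\varpi^{-1}\tau$ is $A$. By (\ref{evol}) the $j$th diagonal $2\times2$ block of $A'$ has trace $2a_jb_j$. The functions $\mathrm{tr}\,A=28$ and $\mathrm{tr}\,A^2=196$ are constant, so $\sum a_jb_j=\sum a_j^3b_j=0$. Moreover $a_j^3=7a_j+p$ and $\det A=p^4$. It follows that
\begin{equation}\label{traces}
\sum b_j=0,\qquad \sum y_j=2,\qquad \sum c_jb_j=2p' .
\end{equation}

Since $d\rho=0$, the form $d\hat\rho$ has type $(2,2)$, and we can separate (\ref{key}) by type. The part of type $(3,1)+(1,3)$ is $p^2\kappa\wedge Z=-dp\wedge\hat\rho$. To solve it, note that
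\[
\mathrm{Re}\,\theta_3\wedge\hat\rho=\omega_3\wedge\mathrm{Re}(\theta_1\wedge\theta_2),\qquad
\mathrm{Re}(\theta_1\wedge\theta_2)\wedge\hat\rho=2*\mathrm{Re}\,\theta_3 .
\]
These identities persist under cyclic permutations and under the action of the maximal torus. They give
\begin{equation}\label{zpart}
\varpi'\wedge\hat\rho=Z\wedge\hat\rho=-2p^{-2}*(A\,dp).
\end{equation}
In the $(2,2)$ part of (\ref{key}) the off--diagonal terms of $d\hat\rho$ are $p\,\kappa\wedge\sum Y_j$, and the coefficient of $\omega_2\wedge\omega_3$ is
\[
\frac{p(y_2+y_3)}{c_1^2}-\frac{3a_1}{c_1}+a_1=\frac{a_1^2}{p}\,(y_2+y_3-3+c_1)=\frac{a_1^2}{p}\,(b_1-4).
\]
We have $\omega_j\wedge Y_j\wedge Y_j=-|Y_j|^2\vol$, and (\ref{traces}) implies $\sum y_j(b_j-4)=2p'-8-\sum b_j^2$. Therefore
\begin{equation}\label{ypart}
p\,\varpi'\wedge d\hat\rho=\Big(2p'-8-\sum b_j^2-p^2\sum\frac{|Y_j|^2}{a_j^2}\Big)\vol .
\end{equation}
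The form $\varpi'/p$ is closed, so $d(p^{-1}\varpi'\wedge\hat\rho)=p^{-1}\varpi'\wedge d\hat\rho$. Substituting (\ref{zpart}) and (\ref{ypart}) we obtain
\[
2p'+2p^2\,\mathrm{div}\big(p^{-3}A\nabla p\big)=8+\sum b_j^2+p^2\sum\frac{|Y_j|^2}{a_j^2},
\]
which implies (\ref{ineq}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{einstein}]
At a local maximum of $|\tau^3|=6p$ we would have $p>0$, $p'=0$ and $\nabla p=0$, and the Hessian of $p$ along the level set would be non--positive. As $A$ is positive definite, the left hand side of (\ref{ineq}) would be at most zero. This is a contradiction.
\end{proof}

\end{document}
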